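# Sharp orders for gradient integrability of elliptic equations in nondivergence form

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $n\ge3$. A *$\Lambda$-solution* is a bounded $u\in C^\infty(B_2)$ satisfying $A(x):D^2u=0$ for some smooth symmetric $A$ with $I\le A\le\Lambda I$. Consider the estimate
$$\|Du\|_{L^p(B_1)}\le C(n,\Lambda,p)\|u\|_{L^\infty(B_2)}\quad\text{for all $\Lambda$-solutions.}\tag{E$_p$}$$
Let $\delta(n,\Lambda)$ be the supremum of the $p>0$ for which (E$_p$) holds. Define $\varepsilon(n,\Lambda)$ in the same way with $D^2u$ in place of $Du$. Let $\Lambda_*(n)$ be the supremum of the $\Lambda$ for which (E$_1$) holds.

### Known results

Le, Sun and Tran [LST] answered a question of Nadirashvili, Tkachev and Vlăduţ by proving $\Lambda_*(n)\le2^{81}$. Their argument, run with a larger amplification factor, gives $\delta\le C/\log\Lambda$ for large $\Lambda$. They ask for $\Lambda_*$, $\delta$ and $\varepsilon$. I know of no later improvement of their counterexample.

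The classical $W^{2,2}$ estimate under the Cordes condition [Co] gives $\Lambda_*(3)\ge4$ and $\Lambda_*(n)\ge\frac{\sqrt n+1}{\sqrt n-1}$. Lin [Li] proved $\varepsilon>0$. Mooney [Mo] obtained a lower bound of order $\Lambda^{1-n}$, which passes to $\delta$ by interpolation.

The best lower bounds on $\varepsilon$ for large $\Lambda$ are due to Nascimento and Teixeira [NT]; for example, $\varepsilon(3,\Lambda)\ge(24-o(1))\Lambda^{-2}$. These bounds hold for supersolutions. Even in that larger class, the upper bound recorded in [NT] is only of order $\Lambda^{-1}$.

### New results

Say that (E$_p$) *fails strongly* if there are $\Lambda$-solutions $u_m$, with coefficients $A_m$, such that:

- $|u_m|\le1$, and all $u_m$ equal one quadratic polynomial outside a fixed compact subset of $B_1$;
- $\|Du_m\|_{L^p(B_1)}\to\infty$;
- $A_m$ converges in $L^1$, and $u_m$ converges uniformly to a function $u$ that is smooth off a compact null set and has $Du\notin L^p(B_1)$.

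For $p=1$ this gives $u\notin BV_{\rm loc}(B_1)$. This is the type of failure proved in [LST] for $\Lambda=2^{81}$.

**Theorem A (sharp order of the gradient exponent).** For every $n\ge3$ and all sufficiently large $\Lambda$,
$$c_n\Lambda^{1-n}\le\delta(n,\Lambda)\le C_n\Lambda^{1-n}.$$
Moreover, (E$_p$) fails strongly for every $p\ge C_n\Lambda^{1-n}$.

**Theorem B (sharp order of the ellipticity threshold).** There are absolute constants $c,C>0$ such that, whenever $1+C/\sqrt n\le\Lambda\le2$,
$$e^{-Cn(\Lambda-1)^2}\le\delta(n,\Lambda)\le e^{-cn(\Lambda-1)^2}.$$
Moreover, $1+2/\sqrt n\le\Lambda_*(n)\le1+C/\sqrt n$ for all $n\ge3$.

In particular, for every $\Lambda>1$ and $p>0$, (E$_p$) fails in all sufficiently high dimensions.

**Theorem C (dimension three).** For $n=3$, (E$_1$) holds for $\Lambda\le7.5$ and fails strongly for $\Lambda=8000$.

The proof of the positive statements also determines Lin's exponent. Write $\det_+X=\prod_i\max(\lambda_i(X),0)$. For $M$ indefinite or zero and $0<p<2$, put
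$$G_M(s)={\det}_+(I+sM)+{\det}_+(I-sM)-2,\qquad \Phi_p(M)=-\int_0^\infty G_M(s)\,s^{-p-1}ds.$$
Let $N_\rho=\operatorname{diag}(-1,\rho,\dots,\rho)$.

**Theorem D (exact Hessian exponent).** Suppose that $n=3$ and $\Lambda>4$, or that $n\ge4$ and $\Lambda$ is sufficiently large. Put $a=\Lambda/(n-1)$. Then $\varepsilon(n,\Lambda)$ is the unique zero in $(0,2)$ of $p\mapsto\Phi_p(N_a)$. Furthermore, $\delta\ge2\varepsilon$, and $\varepsilon(n,\Lambda)\sim2n(n-1)^n\Lambda^{1-n}$ as $\Lambda\to\infty$.

The exact value of $\Lambda_*(3)$ and the leading constant of $\delta$ are not determined here.

The iteration in Lemma 2 and the scaling in Step 1 of §5 come from [LST]. Realizing laminates by Hessians is standard [CFM, AFS], and stopped diagonal laminates are used for the Aleksandrov estimate in [CTW]. Integrating the contact Jacobian over all openings is an idea of [NT]. The function $\Phi_p$ symmetrizes their kernels, and related functions appear in [CTW].

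The main new ingredients are a recycling of the volume lost during amplification, with control of length scales (§§4–5), and a construction based on concentration of measure (§6).

## 2. Tools

For symmetric $M$, let $\|M\|$ be the operator norm and $\|M\|_1$ the trace norm. Put $L(M)=-\lambda_{\min}(M)$ and $R(M)=\lambda_{\max}(M)$. Set
$$\gamma=\frac{\Lambda-1}{\Lambda+1},\qquad \mathcal K_\Lambda=\{M:|\operatorname{tr}M|\le\gamma\|M\|_1\},$$
and define $\mathcal K_\Lambda^\circ$ by strict inequality. The extreme values of $A:M$ over $I\le A\le\Lambda I$ are $\frac{\Lambda+1}2(\operatorname{tr}M\pm\gamma\|M\|_1)$. So Hessians of $\Lambda$-solutions lie in $\mathcal K_\Lambda$.

Conversely, a bounded smooth $u$ with $D^2u\in\mathcal K^\circ_\Lambda$ everywhere is a $\Lambda$-solution. Indeed, a partition of unity gives smooth admissible $A^\pm$ with $\pm A^\pm:D^2u>0$, and a smooth convex combination of these annihilates $D^2u$.

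For indefinite $M$, put $\kappa(M)=\max(L/R,R/L)$. Then
$$(n-1)\kappa(M)<\Lambda\ \Longrightarrow\ M\in\mathcal K_\Lambda^\circ.\tag{1}$$

A *laminate* is a finite binary tree of matrices, all diagonal in one orthonormal basis. Each non-leaf $X$ is a convex combination $\alpha X'+(1-\alpha)X''$ of its children, and the children differ in a single entry. The weights define probabilities $\pi_X$ on the leaves. The intervals $[X',X'']$ are the *segments* of the laminate; we count the root as a degenerate segment. Splitting preserves the mean of $\det(sI+tX)$ for fixed $s,t$.

**Lemma 1.** Let $0<\eta\le1/2$. Take a laminate with root $M$, depth at most $d$, and nodes of norm at most $1/\eta$. Let $Q$ be a cube of side $r$ aligned with its basis. There is $w\in C_c^\infty(Q)$ such that, with $C=C(n,d)$:

1. $M+D^2w$ is everywhere within $\eta$ of a segment, and $|D^3w|\le\eta^{-C}/r$.
2. To each leaf $X$ correspond finitely many aligned subcubes on which $M+D^2w=X$. They have sides at least $\eta^Cr$ and total volume at most $\pi_X|Q|$.
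3. All these cubes are disjoint, and together they have volume at least $(1-\eta)|Q|$.

*Proof.* By scaling, and by iterating with precision $\eta/d$, it suffices to treat $Q=(0,1)^n$ and one split $X'-X''=\beta e_i\otimes e_i$.

Take the $1$-periodic function equal to $(1-\alpha)\beta$ on $(0,\alpha)$ and to $-\alpha\beta$ on $(\alpha,1)$. Mollify it at scale $\eta'=c_n\eta$. The result has mean zero, so it equals $F''$ for a periodic $F$ of mean zero. Let $0\le\chi\le1$ be a standard cutoff in $Q$, equal to $1$ at distance at least $\eta'$ from $\partial Q$. Put $w=\chi\ell^2F(x_i/\ell)$, where $1/\ell=\lceil\eta^{-C}\rceil$. Then
$$D^2w=\chi F''(x_i/\ell)\,e_i\otimes e_i+O(\ell\eta^{-3}),$$
and assertion 1 follows. For the others, take the cubes of a grid of mesh $\eta'\ell$ on which $\chi=1$ and $x_i/\ell$ stays at distance at least $\eta'$ from the jumps. ∎

**Lemma 2.** Let $\Omega$ be an open cube or ellipsoid, and $\mathcal J$ a finite nonempty set of nonzero symmetric matrices. Suppose that for each $J\in\mathcal J$ there are $w_J\in C_c^\infty(\Omega)$ and finitely many disjoint sets $\Omega_i=x_i+r_iO_i\Omega\subset\Omega$, with $O_i$ orthogonal, such that:

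- $J+D^2w_J\in\mathcal K_\Lambda^\circ$ everywhere;
- $J+D^2w_J=t_iO_iJ_iO_i^T$ on $\Omega_i$, where $t_i\ne0$ and $J_i\in\mathcal J$;
- $\sum_i r_i^n|t_ir_i|^p>1$.

Then (E$_p$) fails strongly.

*Proof.* Rescale so that $\Omega\Subset B_1$. Shrink the $\Omega_i$ slightly, so that their closures are disjoint subsets of $\Omega$ and all the sums remain at least some $g>1$.

Start with $u_0=\frac12x\cdot Jx$ and the single cell $\Omega$. On each cell $x_0+rO\Omega$ of generation $m$, the Hessian of $u_m$ has the form $tOJO^T$. Add $tr^2w_J(O^T(x-x_0)/r)$ there. This defines $u_{m+1}$, and the copies of the $\Omega_i$ form generation $m+1$. The $u_m$ are $\Lambda$-solutions, and they are uniformly bounded by the maximum principle. Summing over generation $m$ gives $\sum r^n|tr|^p\ge g^m$.

Fix a ball $B'\subset\Omega$ that misses all the supports of the $w_J$ and all the $\overline{\Omega_i}$. On the copies of $B'$ in generation $m$, we have $u_k=u_m$ for $k\ge m$. Since $\inf_{b\in\mathbb R^n}\int_{B'}|Jx+b|^p>0$, the integral of $|Du_k|^p$ over these copies is at least $cg^m$.

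We may take $A_{m+1}=A_m$ outside the cells of generation $m$. To do so, interpolate between $A_m$ and any coefficient for $u_{m+1}$, using a cutoff supported in those cells and equal to $1$ near $\operatorname{supp}(u_{m+1}-u_m)$.

The unions of the closed cells decrease to a compact null set. Off this set, $u_m$ and $A_m$ are locally eventually independent of $m$. Hence $A_m$ converges in $L^1$. The Krylov–Safonov Hölder estimate [GT, Ch. 9] makes $(u_m)$ equicontinuous, so it converges uniformly. The lower bounds $cg^m$ apply to the limit too. Finally, multiply by a constant so that $|u_m|\le1$. ∎

## 3. The counterexample in Theorem C

Put $m_2=146249/15626\in(9.35,9.36)$, $m_1=(1+m_2)/25$ and $m_3=90+25m_2$. Then $m_1+25m_3=8100$ and $m_1+m_3<325$. Set
$$M=\operatorname{diag}(m_1,-m_2,m_3),\qquad P=\operatorname{diag}(90^2,1,90).$$
These matrices satisfy
$$M-P=-25\operatorname{diag}(m_3,m_1,-m_2).\tag{2}$$

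Let $y=P^{1/2}x$ and $\Omega=\{|y|<1\}$. Choose a smooth $g\ge0$ on $[0,\infty)$ with $g(s)=s$ on $[0,0.9]$, $g=0$ near $[1,\infty)$, and $-9.1\le g'\le1$. Put $w=\int_{|y|}^\infty g$. With $\omega=y/|y|$,
$$D_y^2w=-g'\,\omega\otimes\omega-\frac g{|y|}(I-\omega\otimes\omega),\qquad\text{so}\qquad -I\le D_y^2w\le9.1\,\omega\otimes\omega.$$
Returning to the $x$ variables, we find
$$\operatorname{diag}(1,8000,1):(M+D^2w)<325-8000\cdot9.35+9.1\cdot8100<0,$$
$$\operatorname{diag}(1,1,8000):(M+D^2w)\ge25(8000m_2-m_1-m_3)>0.$$
Thus $M+D^2w\in\mathcal K^\circ_{8000}$ everywhere. On $\{|y|\le0.9\}$ it equals $M-P$.

Let $\theta=90^{-3/2}$, $s=0.9(1+\theta)^{-1/2}$, and $\phi_i=i\pi/1340$ for $1\le i\le1339$. In the $y$ variables, let $\Omega_i$ be the ellipsoid with centre $s\cos\phi_i\,e_2$ and semiaxes $s\sin\phi_i\,(1,\theta,1)$. On $\Omega_i$ we have $|y|^2\le s^2(1+\theta)=0.81$. The $\Omega_i$ are disjoint because
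$$\frac{\cos\phi_i-\cos\phi_{i+1}}{\sin\phi_i+\sin\phi_{i+1}}=\tan\frac\pi{2680}>\theta.$$

In the $x$ variables, $\Omega$ has semiaxes $(90^{-1},1,90^{-1/2})$. The set $\Omega_i$ has semiaxes $r_i(90^{-1/2},90^{-1},1)$, where $r_i=s\sin\phi_i/\sqrt{90}$. This is the same permutation of the axes as in (2). Finally, $\sum_i\sin^4\phi_i=\frac38\cdot1340$, so
$$\sum_i25r_i^4=\frac{25\cdot0.9^4\cdot502.5}{8100(1+\theta)^2}>1.01.$$
Lemma 2 applies with $\mathcal J=\{M\}$ and $p=1$. ∎

## 4. A Markov chain of Hessians

In §§4–5, constants $C$ depend only on $n$. A *state* is a matrix with exactly two distinct eigenvalues $-L<0<R$. Let $m$ denote the multiplicity of $-L$. The state is *balanced* if $R=L$, and *dyadic* if $R/L\in2^{\mathbb Z}$.

**Preparation.** Every indefinite $M$ is the root of a laminate of depth at most $2n$ whose leaves are dyadic states. Choose $R_0\in2^{\mathbb Z}L$ with $R_0\le R<2R_0$. Split each eigenvalue in $(R_0,2R_0)$ to the endpoints of this interval. Then split each non-extreme eigenvalue to the two current extreme eigenvalues. Along all segments, $L$ is constant and $R$ changes by a factor of at most $2$.

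**Moves.** Fix $b\in(1,2]$. If $m\ge2$, the *$L$-move* splits the negative entries one after another into $-bL$ and $R$. Each goes to $R$ with probability $(b-1)L/(R+bL)$. There is one exception: if the first $m-1$ entries all go to $R$, the last is left alone. We call this outcome *exceptional*.

The exceptional leaf is a state with the old $L,R$ and with $m=1$. Every other leaf is a state with eigenvalues $-bL$ and $R$. Along all segments, $R$ is constant and $-\lambda_{\min}\in[L,bL]$.

The *$R$-move* is the mirror image under $M\mapsto-M$. Define a Markov chain $(X_k)$ on states as follows. If $R\ge L$, make an $L$-move when $m\ge2$ and an $R$-move when $m=1$. The latter is possible because $n\ge3$. If $R<L$, use the mirror rule.

**Lemma 3.** Let $b=2$, and start from a dyadic state with $\kappa(X_0)=\kappa_0$. Let $T$ be the first time at which the state is balanced. Then, for $K\ge1$,
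$$\mathbb ET^4\le C(1+\log\kappa_0)^4,\qquad \mathbb P\Big(\max_{k\le T}\kappa(X_k)>K\Big)\le C(\kappa_0/K)^{n-1}.$$

*Proof.* By symmetry we may assume $\rho=R/L>1$. This persists until time $T$.

An $R$-move leads to $m\ge2$ with probability at least $1/3$. From a state with $m\ge2$, the chain becomes balanced without any change of sign with probability at least
$$\prod_{l\ge1}\Big(1-\frac1{2^l+2}\Big)^n=2^{-n}.$$
So the number $U$ of $R$-moves before time $T$ satisfies $\mathbb P(U>i)\le(1-2^{-n}/3)^i$. An $R$-move at most doubles $\rho$. An $L$-move either halves $\rho$, or is exceptional and is followed by an $R$-move. Hence $T\le\log_2\kappa_0+3U$, which proves the first bound.

For the second bound, put
$$W(X)=\det\big((4n+1)I+X/L(X)\big)=(4n)^m(4n+1+\rho)^{n-m}.$$
An $R$-move fixes $L$, so it preserves the mean of $W$. An $L$-move preserves the mean of the positive quantity $\det((4n+1)I+X/(2L))$, where $L$ is the value before the move. Treating the exceptional leaf separately, the new state $X'$ satisfies
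$$\mathbb EW(X')\le(4n+\tfrac12)^m(4n+1+\tfrac\rho2)^{n-m}+(\rho+2)^{1-m}\,4n\,(4n+1+\rho)^{n-1}.$$
As $\rho\to\infty$, the ratio of the right side to $W(X)$ tends to
$$\big(1+\tfrac1{8n}\big)^m2^{m-n}+(4n)^{1-m}\le\tfrac12e^{1/8}+\tfrac1{12}<1.$$
Therefore $\mathbb EW(X')\le W(X)+C$ at every step before $T$. For any stopping time $\tau\le T$, it follows that
$$\mathbb EW(X_\tau)\le W(X_0)+C\,\mathbb ET\le C\kappa_0^{n-1}.$$

We may assume $\kappa_0\le K$. Before $\rho$ exceeds $K$, the chain must visit a state with $m=1$ and $\rho>K/2$. At such a state $W\ge(K/2)^{n-1}$. Markov's inequality finishes the proof. ∎

## 5. The counterexample in Theorem A

Let $Q=(0,1)^n$, and let $\mathcal J$ be the set of indefinite diagonal matrices with entries $\pm1$. Fix $J\in\mathcal J$. After permuting coordinates, $J_{11}=-1$ and $J_{22}=1$. Let $k_0$ be a large integer, to be fixed in terms of $n$, and suppose that $K:=\Lambda/(4n)\ge64^{k_0}$. Constants $C$ do not depend on $k_0$ or $K$.

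### Step 1: amplification on most of the cube

Put $s=2^{k_0}$ and $\eta_0=k_0^{-5}$. Start with the function $\frac12x\cdot Jx$ and the single retained cube $Q$. For a coordinate $i$ and a sign $\sigma$, define the following operation.

Replace the coordinate $x_i$ by the new coordinate $sx_i$. Each retained cube becomes a union of $s$ cubes of the same side, on which the $i$th Hessian entry is $\pm s^{-2}$. Split this entry into $\sigma$, with probability $1-\eta_0$, and a number of modulus at most $2/\eta_0$. Apply Lemma 1 with precision $\eta_0/2$ in each cube. Retain only the subcubes on which the entry is $\sigma$.

Perform this operation for
$$(i,\sigma)=(3,+1),\ (2,-1),\ (1,+1),\ (4,+1),\dots,(n,+1).$$
At each operation, the diagonal entries other than the $i$th include both $1$ and $-1$. So, in the current coordinates, each Hessian $H$ that is created has a diagonal entry at least $1/2$ and one at most $-1/2$. Also $\|H\|\le C/\eta_0$. In the original coordinates this Hessian is $SHS$, with $S$ diagonal and $I\le S\le sI$.

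In the original coordinates, we obtain $v_{k_0}\in\frac12x\cdot Jx+C_c^\infty(Q)$ with
$$\tfrac12\le L(D^2v_{k_0}),\,R(D^2v_{k_0})\le Cs^2/\eta_0,\qquad |D^3v_{k_0}|\le s^3\eta_0^{-C}.$$
Call the cubes retained at the end *primary*. They have total volume at least $1-2n\eta_0$ and sides at least $\eta_0^C/s$. On them the Hessian is balanced and has norm $s^2$.

### Step 2: recycling the remainder

For $k\ge k_0$ we construct $v_k\in\frac12x\cdot Jx+C_c^\infty(Q)$ and a finite family $\mathcal F_k$ of disjoint open cubes in $Q$. Each cube has one of three labels:

- *finished*: the Hessian is a constant balanced state, diagonal in the axes of the cube;
- *live*: the Hessian is a constant dyadic state with $1<\kappa\le K$, diagonal in the axes of the cube;
- *dead*: no condition is imposed.

Finished and dead cubes are never modified again. With $Z_k=Q\setminus\bigcup\mathcal F_k$, we maintain the following properties.

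(i) On $Q$, the Hessian of $v_k$ satisfies $8^{-k}\le L,R\le8^k$ and $\kappa\le4K$.

(ii) $|D^3v_k|\le e^{k^4}$, and all cubes of $\mathcal F_k$ have side at least $e^{-k^4}$.

(iii) $|Z_{k_0}|\le k_0^{-4}$, and $|Z_k|\le e^{-k^2}$ for $k>k_0$.

For large $k_0$, these hold at $k=k_0$ with $\mathcal F_{k_0}$ the family of primary cubes. To pass from $k$ to $k+1$, put
$$r=e^{-k^4},\qquad\eta=e^{-2(k+1)^2},\qquad\ell=\eta^4r.$$

*Live cubes.* On each live cube, realize one step of the chain with $b=2$, using Lemma 1 with precision $\eta$. Replace the cube by the resulting subcubes.

*The set $Z_k$.* Consider the cubes $S$ of a grid of mesh $\ell$ that are contained in $Z_k$. They cover $Z_k$ up to volume $C\ell/r$, because the uncovered part lies within $\sqrt n\,\ell$ of $\partial Q$ or of the boundary of a cube of $\mathcal F_k$. Let $P_S$ be the second-order Taylor polynomial of $v_k$ at the centre of $S$, and let $M_S=D^2P_S$. If $\kappa(M_S)>K$, add $S$ to the family as a dead cube.

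Otherwise, replace $v_k$ in $S$ by $v_k+\chi(P_S-v_k)$. Here $\chi\in C_c^\infty(S)$ equals $1$ on the concentric cube $(1-\eta)S$, and $|D^j\chi|\le C(\eta\ell)^{-j}$ for $j\le3$. By (ii), the new Hessian is within $C\ell/(r\eta^2)\le\eta$ of $M_S$, and the third derivatives are at most $C\eta^{-3}/r$. Fill $(1-\eta)S$, up to a fraction $C\eta$, with cubes of side $\eta\ell$ aligned with an eigenbasis of $M_S$. In each, realize the preparation laminate of $M_S$ with precision $\eta$, and add the resulting subcubes to the family.

Label each new subcube finished, live or dead according as $\kappa=1$, $1<\kappa\le K$ or $\kappa>K$.

We check (i)–(iii). Every laminate used has a root with $\kappa\le K$. Along its segments, one of $L,R$ is fixed and the other changes by a factor of at most $2$. The additional error $\eta$ is much smaller than $8^{-k}$, so (i) persists. The new sides are at least $\eta^Cr$ and the third derivatives are at most $\eta^{-C}/r$. This gives (ii), since $(k+1)^4-k^4\ge2C(k+1)^2$ for large $k_0$. Finally, $|Z_{k+1}|\le C\eta\le e^{-(k+1)^2}$.

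### Step 3: volumes and length scales

Every non-primary cube equals, or descends from, a unique grid cube $S\subset Z_k$ chosen at some step $k$. By Lemma 1(2), the descendants of $S$ that follow a given branch of the preparation and of the chain have total volume at most $|S|$ times the probability of that branch. The chain starts with $\kappa_0\le2\cdot64^k$.

A grid cube dies immediately only if $K<64^k$. Together with Lemma 3, this bounds the total dead volume by
$$C\sum_{k\ge k_0}|Z_k|\,64^{k(n-1)}K^{1-n}\le C_1K^{1-n},\qquad C_1=C_1(n,k_0).\tag{3}$$
Lemma 3 also gives $\mathbb E(k+1+T)^4\le Ck^4$, and (iii) gives $\sum_k k^4|Z_k|\le C$. Hence the live volume in $\mathcal F_N$ is at most $CN^{-4}$.

Let $r_i$ and $t_i$ be the sides and Hessian norms of the finished cubes in $\mathcal F_N$. A branch that starts at step $k$ and is balanced at time $T$ produces finished cubes of $\mathcal F_{k+1+T}$. By (i) and (ii), these satisfy $\log(t_ir_i)\ge-2(k+1+T)^4$. The non-primary cubes therefore contribute at least $-C\sum_kk^4|Z_k|\ge-C$ to $\sum_i r_i^n\log(t_ir_i)$. On the primary cubes, $t_ir_i\ge s\eta_0^C$. Thus
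$$\sum_ir_i^n\log(t_ir_i)\ge\tfrac12(k_0\log2-C\log k_0)-C.$$
Fix $k_0=k_0(n)$ so that the right side is at least $1$.

For large $N$, (3) and the bounds on the live volume and on $|Z_N|$ give $\sum_ir_i^n\ge1-2C_1K^{1-n}$. Since $x^p\ge1+p\log x$,
$$\sum_ir_i^n(t_ir_i)^p\ge1-2C_1K^{1-n}+p.$$
By (i) and (1), $D^2v_N\in\mathcal K_\Lambda^\circ$. Lemma 2 now gives strong failure for every $p>2C_1K^{1-n}$. This proves the upper bound in Theorem A. The lower bound follows from Theorem D. ∎

## 6. The counterexample in Theorem B

All constants in this section are absolute. Assume $1+C/\sqrt n\le\Lambda\le2$ with $C$ large.

### Building blocks

Let $\xi_1,\xi_2,\xi_3$ be unit vectors in $\mathbb R^2$ with sum zero, and put $f(z)=\sum_l\cos(\xi_l\cdot z)$. This function is periodic, with cell $\Pi=\{0\le\xi_1\cdot z,\ \xi_2\cdot z<2\pi\}$. It satisfies $\Delta f=-f$, and both $f$ and $|Df|^2-\frac32$ have mean zero.

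Moreover, $D^2f$ never vanishes. Indeed, the matrices $\xi_l\otimes\xi_l$ are linearly independent, and three odd multiples of $\pi/2$ cannot sum to zero.

Let $m=\lfloor n/4\rfloor$ and write $x=(x^0,x^1,x')$, with $x^0,x^1\in(\mathbb R^2)^m$. For an integer $\lambda\ge4$ and $j\ge1$, put
$$S_j(x)=\frac1m\sum_{i=1}^mf\big(\lambda^jx_i^{\,j\bmod2}\big),\qquad H_j=\lambda^{-2j}D^2S_j.$$
With constants independent of $\lambda$, and with $0<c_0\le1$,
$$\operatorname{tr}H_j=-S_j,\qquad c_0\le\|H_j\|_1\le C,\qquad|DS_j|^2\le C\lambda^{2j}/m.\tag{4}$$

Put $\eta=c_1\gamma$, where $c_1$ is a small constant chosen below. Then $\sigma^2:=\eta^2m$ is comparable to $n(\Lambda-1)^2$, and we may assume that it is large. Let $S_0=\beta|x|^2$ and $H_0=D^2S_0$. Take $\beta>0$ so small that:

- $\|H_0\|_1\le\eta$;
- $|DS_0|^2\le1/m$ on $\{S_0\le2\eta\}$;
- $S_0\le\eta$ on $\mathcal P:=\Pi^{2m}\times[0,1]^{n-4m}$.

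For $i\ge0$, choose a cutoff $0\le\psi_i\le1$ supported in $\{|s|\le1+2^{-i}\}$ and equal to $1$ near $\{|s|\le1+2^{-i-1}\}$, with $|\psi_i'|\le C2^i$ and $|\psi_i''|\le C4^i$. Define
$$\chi_k=\prod_{j=0}^k\psi_{k-j}(S_j/\eta).$$
If $j<k$, then $\chi_j=1$ near $\operatorname{supp}\chi_k$.

Let $q$ be a harmonic quadratic in the variables $x^0$ with $\|D^2q\|_1=1$. With $\mu=2\lambda$, set
$$u_N=q+\sum_{k=1}^N\mu^k\lambda^{-2k}\chi_kS_k.$$
The functions $u_N-q$ are uniformly bounded and supported in the ball $\{S_0\le2\eta\}$.

### Ellipticity

Fix $x$, and let $k\in[1,N]$ be the largest index with $x\in\operatorname{supp}\chi_k$. If there is none, then $D^2u_N(x)=D^2q\in\mathcal K^\circ_\Lambda$.

Write $\chi_kS_k=F(S_0,\dots,S_k)$. At $x$ we have $|S_j|\le2\eta$ for $j\le k$. So the partial derivatives of $F$ satisfy $|F_j|\le C2^{k-j}$ and $|F_{ij}|\le C2^{2k-i-j}/\eta$. By the chain rule,
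$$D^2u_N=\Big(D^2q+\sum_{1\le j<k}\mu^jH_j\Big)+\mu^k(F_kH_k+E+E'),$$
where
$$E=\sum_{0\le j<k}F_j\lambda^{2(j-k)}H_j,\qquad E'=\lambda^{-2k}\sum_{i,j}F_{ij}\,DS_i\otimes DS_j.$$
By (4) and the choice of $S_0$,
$$\|E\|_1\le C\lambda^{-2},\qquad|\operatorname{tr}E|\le C\eta\lambda^{-2},\qquad\|E'\|_1\le\frac C{\eta m}\le C\eta.$$

The last term in the first bracket is $\mu^{k-1}H_{k-1}$, or $D^2q$ if $k=1$. This term and $H_k$ act on orthogonal subspaces, so their trace norms add. The other terms in that bracket have total trace norm at most $C\mu^{k-2}$. Therefore
$$\mu^{-k}\|D^2u_N\|_1\ge\frac{c_0}{2\lambda}-\frac C{\lambda^2}-C\eta,\qquad\mu^{-k}|\Delta u_N|\le C\eta.$$
First fix $\lambda$ large, and then fix $c_1$ small. We obtain $D^2u_N\in\mathcal K_\Lambda^\circ$ everywhere.

### Size of the gradient

Let $x$ be uniformly distributed in $\mathcal P$. Let $\mathcal G_l$ be the $\sigma$-algebra generated by the first $l$ base-$\lambda$ digits of $\xi_1\cdot z/2\pi$ and $\xi_2\cdot z/2\pi$, for all $2m$ planar components $z$ of $x$. Define $\widetilde S_j$ like $S_j$, with $|Df|^2-\frac32$ in place of $f$.

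For $V\in\{S_j,\widetilde S_j\}$ with $j\ge1$, we have $\mathbb E[V|\mathcal G_j]=0$. Hence
$$V=\sum_{i\ge1}Y_i(V),\qquad Y_i(V)=\mathbb E[V|\mathcal G_{j+i}]-\mathbb E[V|\mathcal G_{j+i-1}].$$
Given $\mathcal G_{j+i-1}$, the variable $Y_i(V)$ is an average of $m$ independent centred variables, each bounded by $B=C\lambda^{1-i}$. By Hoeffding's inequality, such an average exceeds $t$ in modulus with probability at most $2e^{-mt^2/2B^2}$. So
$$\mathbb P\big(|Y_i(V)|>2^{-i}\eta\ \big|\ \mathcal G_{j+i-1}\big)\le\tau_i:=2e^{-c\sigma^24^i}.$$
For large $\sigma$, we have $\tau:=2\sum_i\tau_i\le e^{-c\sigma^2}\le1/2$.

Let $\mathcal E_l\in\mathcal G_l$ be the event that $|Y_i(V)|\le2^{-i}\eta$ for both choices of $V$, whenever $1\le j\le N$, $i\ge1$ and $i+j=l$. Then
$$\mathbb P(\mathcal E_l^c\,|\,\mathcal G_{l-1})\le a_l:=2\sum_{1\le j\le N,\ j<l}\tau_{l-j}.$$
Here $a_l\le\tau$ and $\sum_la_l=N\tau$. Consequently
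$$\mathbb P\Big(\bigcap_l\mathcal E_l\Big)\ge\prod_l(1-a_l)\ge e^{-2N\tau}.$$

On this intersection, $|S_j|,|\widetilde S_j|\le\eta$ for $1\le j\le N$. So $\chi_N=1$ near $x$, and
$$|DS_N|^2=\lambda^{2N}m^{-1}\big(\tfrac32+\widetilde S_N\big)\ge\lambda^{2N}/m.$$
It follows that
$$\int_{\mathcal P}|Du_N-Du_{N-1}|^p\ge|\mathcal P|\,m^{-p/2}\,(2^pe^{-2\tau})^N.$$
Rescale so that $\{S_0\le2\eta\}\subset B_1$. Then (E$_p$) fails whenever $p\log2>2\tau$, which gives $\delta\le e^{-cn(\Lambda-1)^2}<1$.

In particular, $\Lambda_*(n)\le1+C/\sqrt n$ for large $n$. For the remaining $n$, add dummy variables to the example of §3 and enlarge $C$. The lower bound on $\Lambda_*(n)$ is the Cordes bound quoted in §1. The lower bound on $\delta$ is proved in §7. ∎

## 7. The positive estimates

For indefinite $M$, we have $G_M(s)=O(s^2)$ near $0$ and $G_M(s)=-2$ for large $s$. Thus $\Phi_p$ is finite, continuous, even and $p$-homogeneous on indefinite matrices.

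**Proposition 4.** Let $0<p<2$. Suppose that $\Phi_{p'}>0$ on $\mathcal K_\Lambda\setminus\{0\}$ for all $0<p'\le p$. Then every $\Lambda$-solution satisfies
$$\|D^2u\|_{L^p(B_1)}+\|Du\|_{L^{2p}(B_1)}\le C(n,\Lambda,p)\|u\|_{L^\infty(B_2)}.$$

*Proof.* Assume $|u|\le1$. For $x\in B_{3/2}$, let $\theta_\pm(x)$ be the least $t\ge0$ such that
$$\pm\big(u(z)-u(x)-Du(x)\cdot(z-x)\big)\ge-\tfrac t2|z-x|^2\quad\text{for all }z\in\overline{B_{7/4}}.$$
Put $\Theta=1+\theta_++\theta_-$, which is bounded because $u$ is smooth. Clearly $\|D^2u\|\le\Theta$. Taking $|z-x|=\Theta^{-1/2}/4$ gives $|Du|^2\le C\Theta$. It therefore suffices to bound $\int_{B_1}\Theta^p$.

We claim that
$$\int_{B_r}\Theta^{p'}\le C\int_{B_{r'}}\Theta^q\tag{5}$$
whenever $1\le r<r'\le\frac32$, $0\le q\le1$, $0<p'\le p$ and $p'<1+q$. Applying (5) with $(q,p')=(0,p/2)$ and then with $(q,p')=(p/2,p)$ proves the proposition.

Take $0\le\zeta\in C_c^\infty(B_{r'})$ with $\zeta=1$ on $B_r$. For $y\in B_{r'}$ and $t\ge100$, let
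$$u_t(y)=\min_{x\in\overline{B_{7/4}}}\big(u(x)+\tfrac t2|x-y|^2\big).$$
A minimizer $x=x(y)$ has $d:=|x-y|\le2/\sqrt t$, so it is interior. Hence $y=x+Du(x)/t$, and $\theta_+(x)\le t$ if $x\in B_{3/2}$. The function $u_t$ is Lipschitz, and $Du_t(y)=t(y-x(y))$ almost everywhere. The area formula gives
$$\int_{B_{r'}}\zeta(x(y))\,dy\le\int_{\{\theta_+\le t\}}\zeta\det(I+D^2u/t)\,dx.\tag{6}$$

Next,
$$\tfrac t2d^2\le u(y)-u(x)\le C\Theta(y)^{1/2}d+\tfrac12\Theta(y)d^2.$$
Use this when $t\ge2\Theta(y)$, and use $|u|\le1$ otherwise. In both cases
$$td^2+|u(y)-u_t(y)|\le C(\Theta(y)/t)^q.$$
Since $\zeta(x(y))=\zeta(y)-D\zeta(y)\cdot Du_t(y)/t+O(d^2)$, integration by parts shows that the left side of (6) equals
$$\int\zeta+\frac1t\int u\,\Delta\zeta+O\Big(t^{-1-q}\int_{B_{r'}}\Theta^q\Big).$$
Add the corresponding inequality for $-u$. The middle terms cancel, and we obtain
$$\int\zeta\,h(x,t)\,dx\le Ct^{-1-q}\int_{B_{r'}}\Theta^q,\qquad h:=2-\sum_\pm\mathbf 1_{\{\theta_\pm\le t\}}\det(I\pm D^2u/t).\tag{7}$$

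Write $M=D^2u(x)\in\mathcal K_\Lambda$. Then $\theta_\pm\ge c\|M\|$, so $|h|\le C$ for all $t>0$. Moreover,
$$h=-G_M(1/t)+\sum_\pm\mathbf 1_{\{t<\theta_\pm\}}{\det}_+(I\pm M/t).$$
By compactness, $\Phi_{p'}(M)\ge c\|M\|^{p'}$. Also $\det_+(I\pm M/t)\ge2^{-n}$ for $t\ge2\|M\|$. Hence
$$\int_{100}^\infty h\,t^{p'-1}dt\ge c\|M\|^{p'}+c\sum_\pm\big(\theta_\pm^{p'}-(2\|M\|)^{p'}\big)_+-C\ge c\,\Theta^{p'}-C.$$
Multiply (7) by $t^{p'-1}$ and integrate over $t\ge100$. Fubini's theorem applies because, for fixed $u$, $h=O(t^{-2})$ uniformly in $x$. This proves (5). ∎

**The lower bound in Theorem B.** Here $\gamma\le1/3$ and $n\gamma^2\ge1$. Let $M\in\mathcal K_\Lambda$ with $\|M\|_1=1$. The convex function $\varphi(x)=x-\log(1+x)$ satisfies $\varphi(x)\ge x^2/(2+2x)$ for $x\ge0$. Also $\log(1+x)\le x-\varphi(|x|)$ for $x>-1$. Jensen's inequality gives
$${\det}_+(I\pm sM)\le\exp\big(\gamma s-n\varphi(s/n)\big).$$
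Put $s_1=12\gamma n$. For $s\ge s_1$, the right side is at most $e^{-\gamma s/5}\le1/2$. For $s\le s_1$, it is at most $e^{\gamma s}\le1+(s/s_1)e^{\gamma s_1}$. Thus
$$\Phi_p(M)\ge s_1^{-p}\Big(\frac1p-\frac{2e^{12n\gamma^2}}{1-p}\Big)>0\qquad\text{for }0<p\le\tfrac14e^{-12n\gamma^2}.$$
Proposition 4 completes the proof of Theorem B. ∎

## 8. Proof of Theorem D and of the estimate in Theorem C

Let $\sigma_i(M)$ be the elementary symmetric functions of the eigenvalues. For indefinite $M$ and $p\ne1$, direct integration gives
$$\Phi_p(M)=\sum_{i=0}^n\frac{\sigma_i(M)\,\big(L^{p-i}+(-1)^iR^{p-i}\big)}{p-i}.\tag{8}$$

### The zero of $\Phi_p(N_a)$

On $(0,1/a]$, the function $G_{N_a}$ equals $2a(a-2)s^2$ if $n=3$, and is at least $(2-C/a)a^2s^2$ in general. So it is positive there. For $s\ge1/a$, the function $G_{N_a}+2=(1-s)_+(1+as)^{n-1}$ is log-concave. Hence $G_{N_a}$ changes sign exactly once, at some $s_0$.

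It follows that $s_0^p\Phi_p(N_a)$ is strictly decreasing in $p$. It tends to $+\infty$ as $p\to0$ and to $-\infty$ as $p\to2$. Call its unique zero $p_*$.

For $p=\beta a^{1-n}$ with $\beta>0$ fixed, letting $a\to\infty$ gives
$$p\,\Phi_p(N_a)\to2-\beta\int_0^1(1-s)s^{n-2}ds=2-\frac\beta{n(n-1)}.$$
Therefore $p_*\sim2n(n-1)a^{1-n}=2n(n-1)^n\Lambda^{1-n}$.

### The estimate for $p<p_*$

By Proposition 4, it suffices to show that $\Phi_p>0$ on $\mathcal K_\Lambda\setminus\{0\}$ for all $p<p_*$. Replace the negative eigenvalues of $M$ by their mean, and the nonnegative ones by their mean. This preserves $\mathcal K_\Lambda$. By the AM–GM inequality it does not increase $\Phi_p$. So we need only consider states.

Note also that $\rho\mapsto\Phi_p(N_\rho)$ is concave on $(0,\infty)$, since $G_{N_\rho}(s)$ is convex in $\rho$.

*The case $n\ge4$.* Up to sign and scale, $L=1\le R\le n\Lambda$. If $R=1$, or if at most $n-2$ eigenvalues are positive, then (8) gives $p\Phi_p\ge2-Cp\Lambda^{n-2}>0$ for large $\Lambda$. The remaining states are $N_\rho$ with $1<\rho\le a$. For these, positivity follows by concavity.

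*The case $n=3$.* Up to sign and scale, the states in $\mathcal K_\Lambda$ are $N_\rho$ with $1/(4a)\le\rho\le a$. By concavity, it suffices to prove $\Phi_p(N')\ge\Phi_p(N_a)$ for $N'=\operatorname{diag}(2a,-\frac12,-\frac12)=-2aN_{1/(4a)}$. We have the polynomial identity
$$\det(I+sN_a)-\det(I+sN')=(a+\tfrac12)s^2(a-\tfrac12-as).$$
So $\det_+(I+sN_a)-\det_+(I+sN')$ is nonnegative for $s\le s_1:=1-1/(2a)$ and nonpositive for $s\ge s_1$.

The difference $\det_+(I-sN_a)-\det_+(I-sN')$ is nonnegative for all $s$. This follows from the identity if $s\le1/(2a)$, and for larger $s$ its second term is zero. The difference vanishes for $s\ge1/a$, and $1/a<s_1$.

Thus $G_{N_a}-G_{N'}$ is nonnegative before $s_1$ and nonpositive after it. Consequently
$$s_1^p\big(\Phi_p(N')-\Phi_p(N_a)\big)\ge\int_0^\infty(G_{N_a}-G_{N'})\frac{ds}s=\frac{a(a-2)}6+\frac1{12a}-\frac1{96a^2}>0.$$
The integral is evaluated by letting $p\to0$ in (8).

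In both cases we conclude that $\varepsilon\ge p_*$ and $\delta\ge2p_*$.

### Completion of Theorem C

For $n=3$, formula (8) reads
$$\Phi_p(N_a)=\frac{(2-p)(3-p)-2p(3-p)a-p(1-p)a^2+2(3-p)a^p-2pa^{p-1}}{p(1-p)(2-p)(3-p)}.$$
At $p=1/2$ and $a=15/4$, the numerator is $\frac{71}{2\sqrt{15}}-\frac{585}{64}>0$. So $p_*>1/2$ for $\Lambda=7.5$, and (E$_1$) holds. ∎

### Failure of the Hessian estimate for $p>p_*$

Choose $q$ with $p_*<q<\min(p,2)$, and then $a'\in(2,a)$ with $\Phi_q(N_{a'})<0$. Fix a large $T$. Let $b=e^h$, where $h=(\log a')/l$ and $l$ is a large integer. Constants below are independent of $T$ and $h$.

There is a traceless state with $\kappa\le2$, having $\lfloor n/2\rfloor$ negative eigenvalues. For it, $G_M\le0$ by AM–GM, so $\Phi_q>0$. By continuity, for small $h$ there is a state $X_0$ with $\|X_0\|=1$, $R/L\in b^{\mathbb Z}$, $\kappa<a'$ and $\Phi_q(X_0)\ge c$.

Run the chain of §4 from $X_0$ for $N=\lfloor T/h\rfloor$ steps. Stop it early only if it reaches a multiple of $N_{a'}$, up to permutation of the entries. Then $\kappa\le a'$ on every segment, so all segments lie in $\mathcal K_\Lambda^\circ$ by (1). Also $\|X_k\|\le e^T$.

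Consider an $L$-move from a state $X$. It preserves the mean of $\det_+(I-sX)=\mathbf 1_{\{s\le1/R\}}\det(I-sX)$. It also preserves the mean of $\det_+(I+sX)$, unless $1/(bL)<s<1/L$. In that range, $\det_+(I+s\,\cdot)=O(h)$ at every node. So the move changes the mean of $\Phi_q$ by $O(h^2\|X\|^q)$. The same is true of $R$-moves. Hence
$$\mathbb E\,\Phi_q(X_N)\ge c-CTe^{qT}h.$$

Stopped branches contribute negatively to this mean. Each move is exceptional with probability at most $2h$. So the probability of at least $N/2$ exceptional moves is at most $4h$.

Let $\mathcal E$ be the event that the chain has not stopped and has made fewer than $N/2$ exceptional moves. For $h$ small in terms of $T$, it follows that $\mathbb E[\|X_N\|^q\mathbf 1_{\mathcal E}]\ge c$. Every non-exceptional move multiplies $LR$ by $e^h$, so $\|X_N\|\ge ce^{T/4}$ on $\mathcal E$. Therefore
$$\mathbb E\|X_N\|^p\ge ce^{(p-q)T/4}.$$

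Realize this finite laminate on a fixed cube in $B_1$, using Lemma 1 with $\eta$ sufficiently small. We obtain a $\Lambda$-solution $u=\frac12x\cdot X_0x+w$. By the maximum principle $|u|\le2$ in $B_2$, while $\int_{B_1}\|D^2u\|^p\ge ce^{(p-q)T/4}$. Since $T$ is arbitrary, $\varepsilon\le p_*$. This proves Theorem D, and with it the lower bound in Theorem A. ∎

## References

[AFS] K. Astala, D. Faraco, L. Székelyhidi Jr., *Convex integration and the $L^p$ theory of elliptic equations*, Ann. Sc. Norm. Super. Pisa (5) 7 (2008).

[CFM] S. Conti, D. Faraco, F. Maggi, *A new approach to counterexamples to $L^1$ estimates*, Arch. Ration. Mech. Anal. 175 (2005).

[Co] H. O. Cordes, *Zero order a priori estimates for solutions of elliptic differential equations*, Proc. Sympos. Pure Math. 4 (1961).

[CTW] S. Chen, N. S. Trudinger, X.-J. Wang, *Sharp maximum estimates for linear uniformly elliptic equations with measurable coefficients*, arXiv:2610.23596.

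[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[Li] F.-H. Lin, *Second derivative $L^p$-estimates for elliptic equations of nondivergent type*, Proc. Amer. Math. Soc. 96 (1986).

[LST] N. Q. Le, Q. Sun, H. V. Tran, *Unbounded variation solutions for uniformly elliptic equations in nondivergence form in dimension three*, arXiv:2608.13380.

[Mo] C. Mooney, *A proof of the Krylov–Safonov theorem without localization*, Comm. Partial Differential Equations 44 (2019).

[NT] T. M. Nascimento, E. V. Teixeira, *Sharp Hessian integrability for fully nonlinear elliptic supersolutions in low dimensions*, arXiv:2609.06817.
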